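\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Rc}{R^{*}_w}

\title{A critical window for the minimum distance of LDPC codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\normalsize
Consider binary linear codes of length $n$ and rate $\frac{w-2}{w+1} - \eps$ whose parity checks have weight at most $w$. We determine their best possible minimum distance, up to a logarithmic factor, for all small $\eps$ of either sign. There is a critical window of width about $n^{-1/3}$. The distance is about $\eps^2 n$ at rates below the window, about $n^{1/3}$ inside it, and of exact order $|\eps|^{-1}\log n$ above it. It follows that the rate-distance function of LDPC codes has a singularity of exponent $1/2$ at zero. We also show that $1-2/r$ is the optimal distance exponent of repeat-accumulate type codes with column weight $r$, which closes a gap left by Tillich and Z\'emor and by Arnault et al.

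The main step shows that a code near the critical rate either has a short codeword, found through non-backtracking walks, or contracts to a dense 3-uniform hypergraph.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A theorem of Gallager \cite{Gal} says that sparse parity checks are compatible with linear distance. If $3 \leq r < w$, then a random binary code of length $n$, in which every bit lies in $r$ checks and every check has $w$ bits, typically has minimum distance proportional to $n$. Its rate is at least $1 - r/w$. For $r = 2$ the situation is quite different: the codewords are unions of cycles in a graph, and the distance is at most logarithmic in $n$.

How does the best possible distance pass from linear to logarithmic as the rate increases? We answer this question, up to a logarithmic factor, for the class of all codes with checks of weight at most $w$. No assumption is made about the number of checks that contain a bit. Two lines of earlier work bear on the question.

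The first concerns the largest asymptotic rate $R_w(\delta)$ of such codes at relative distance $\delta$. Burshtein, Krivelevich, Litsyn and Miller \cite{BKLM} bounded $R_w(\delta)$ from above, and improvements in various ranges are due to Ben-Haim and Litsyn \cite{BL}, Iceland and Samorodnitsky \cite{IS}, Shangguan and Yang \cite{SY} and, for $w=3$, Alrabiah and Guruswami \cite{AG}. These results leave open the behaviour of $R_w(\delta)$ for small $\delta$. For example, the bounds of \cite{BKLM, SY} tend to $1 - 1/w$ as $\delta \to 0$, while Gallager's codes reach $1 - 3/w$.

The second concerns bits that lie in exactly two checks. They form a graph on the set of checks, and linear distance requires this graph to be close to a forest; see \cite{OTA, AT} for conditions of this kind. A much studied borderline case is that of repeat-accumulate type codes, where the graph is a single cycle and every other bit lies in $r \geq 3$ checks. Tillich and Z\'emor \cite{TZ} proved that their distance is $O(n^{1-1/r})$, and Bazzi, Mahdian and Spielman \cite{BMS} obtained the same exponent for turbo-like codes. Arnault, Gaborit, Rozendaal, Saussay and Z\'emor \cite{AGRSZ} lowered the exponent of \cite{TZ} to $1 - 1/(r-1) + o(1)$. Random constructions, which go back to Kahale and Urbanke \cite{KU} for turbo codes, give only the exponent $1 - 2/r$.

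The location of the transition is suggested by a simple count. Suppose there are $m$ checks, every bit lies in at least two of them, and the bits lying in exactly two form a forest. Then $wm \geq 3n - m$, so that $1 - m/n$ is at most
$$\Rc = \frac{w-2}{w+1}.$$
This count says nothing about how large the distance can be at rates near $\Rc$. It also ignores bits that lie in a single check. Such bits cannot simply be discarded, because removing them and their checks creates new ones, and the process may consume all the checks.

We prove that at rate $\Rc - \eps$ the best distance is, up to logarithms, $\eps^2 n$ when $\eps \geq n^{-1/3}$, then $n^{1/3}$ when $|\eps| \leq n^{-1/3}$, and finally $1/|\eps|$ when $\eps \leq - n^{-1/3}$. In the last regime we identify the logarithm as well. We deduce that $\Rc - R_w(\delta) = \delta^{1/2 + o(1)}$ as $\delta \to 0$. We also prove that the exponent $1-2/r$ cannot be beaten by any repeat-accumulate type code.

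\subsection{Tanner graphs and their excess} \label{sec:tanner}

A \emph{Tanner graph} $G$ is a finite bipartite multigraph whose two kinds of vertices are called \emph{bits} and \emph{checks}. A \emph{codeword} is a set $x$ of bits such that every check is joined to $x$ by an even number of edges. If there are $n$ bits and $m$ checks, the codewords form a binary linear code of length $n$ and dimension at least $n-m$. The \emph{distance} $d(G)$ is the least size of a non-empty codeword.
\smallskip

\paragraph{\textbf{Optimal distance and rate.}}
For integers $w \geq 3$ and $1 \leq k \leq n$, let $d_w(n,k)$ be the largest minimum distance of a binary linear code of length $n$ and dimension at least $k$ whose dual is spanned by vectors of weight at most $w$. It is non-increasing in $k$. The rate-distance function is
$$R_w(\delta) = \limsup_{n \to \infty} \, \max \{ k/n : d_w(n,k) \geq \delta n\}.$$

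\paragraph{\textbf{Excess.}}
The \emph{excess} of a Tanner graph with $n$ bits is
$$Z(G) = \sum_{\text{checks}\; a} \big(1 + \max\{\deg a, 3\}\big) - 3n.$$
Suppose there are $n-k$ checks and the average of $\max\{\deg a, 3\}$ over them is at most $w$. Writing $k/n = \Rc - \eps$, we have
\begin{equation} \label{eqn:excess}
Z(G) \leq (w+1)(n-k) - 3n = (w+1)\,\eps n.
\end{equation}
So the excess measures how far the rate lies below the critical rate associated to the average check degree.

\subsection{Statement of results} \label{sec:theorems}

All logarithms are natural unless a base is shown. The letters $c$ and $C$ denote positive constants whose values may change between statements.

\begin{theorem} \label{thm:excess}
There are absolute constants $c$ and $C$ with the following property. Let $G$ be a Tanner graph with $n$ bits, $m$ checks and excess $Z$, where $1 \leq m < n$. Put $k = n-m$.

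I) If $Z < 0$ then
$$d(G) \leq C \Big(1 + \frac{m}{|Z|}\Big) \log n.$$

II) If $\max\{Z,1\} \leq t \leq ck$ then
$$d(G) \leq C \Big(1 + \frac{m}{t}\Big) \Big(\log n + \frac{t^3}{k^2} \log \frac{k}{t}\Big).$$
\end{theorem}

Our main result describes the whole transition.

\begin{theorem} \label{thm:window}
For every integer $w \geq 3$ there are positive constants $c, C, \eps_0$ and $n_0$ with the following property. Let $n \geq n_0$ and $k/n = \Rc - \eps$, where $|\eps| \leq \eps_0$.

I) Below the window: if $\eps \geq n^{-1/3}$ then
$$c\, \eps^2 n \leq d_w(n,k) \leq C\, \eps^2 n \log (1/\eps).$$

II) Inside the window: if $-(\log n / n)^{1/3} \leq \eps \leq n^{-1/3}$ then
$$c\, n^{1/3} (\log n)^{2/3} \leq d_w(n,k) \leq C\, n^{1/3} \log n.$$

III) Above the window: if $\eps \leq -(\log n / n)^{1/3}$ then
$$c\, \frac{\log n}{|\eps|} \leq d_w(n,k) \leq C\, \frac{\log n}{|\eps|}.$$
\end{theorem}

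The two bounds differ by a factor of order $\log(1/\eps)$ in part I and $(\log n)^{1/3}$ in part II. We do not close these gaps. Both come from a single question about hypergraphs, stated in Section \ref{sec:future}.

Part I has the following consequence for the rate-distance function.

\begin{theorem} \label{thm:rate}
For every integer $w \geq 3$ there are constants $c$ and $C$ such that, for all sufficiently small $\delta > 0$,
$$\Rc - C \sqrt{\delta} \; \leq \; R_w(\delta) \; \leq \; \Rc - c \sqrt{\frac{\delta}{\log (1/\delta)}}\,.$$
\end{theorem}

The last result concerns the codes studied in \cite{TZ, AGRSZ}.

\begin{theorem} \label{thm:ra}
For every integer $r \geq 3$ there are constants $c$ and $C$ with the following property. Let $P$ be the vertex-edge incidence matrix of a cycle of length $m$. Let $Q$ be a binary $m \times k$ matrix with columns of weight $r$ and no zero row, and put $n = m+k$. Then the code with parity check matrix $[P \,|\, Q]$ has minimum distance at most
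$$C\, n^{1-2/r} \log n.$$
If $m = rk$ then some choice of $Q$ gives minimum distance at least $c\, n^{1-2/r}$.
\end{theorem}

The new part of Theorem \ref{thm:ra} is the upper bound. Lower bounds with this exponent are familiar from \cite{KU, TZ}, and we include the short proof for completeness.

\subsection{Outline of the paper}
Section \ref{sec:pre} collects the Moore bounds for graphs and hypergraphs, together with some operations on Tanner graphs. Section \ref{sec:short} contains the proof of Theorem \ref{thm:excess}. There we cut the graph formed by the bits of degree two into pieces and contract each piece. For accumulators and convolutional encoders this idea appears in Breiling's logarithmic bound for turbo codes \cite{Bre} and in \cite{BMS, TZ}. The new point is that, in an arbitrary Tanner graph without short codewords, the excess controls both the number of pieces and the number of bits of degree one. Section \ref{sec:window} proves Theorems \ref{thm:window}, \ref{thm:rate} and \ref{thm:ra}. The constructions there use the first moment method and expurgation, in the tradition of \cite{Gal, KU}.

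\section{Preliminaries} \label{sec:pre}

Implied constants in this section and the next are absolute.

\subsection{Non-backtracking walk and short cycles}

The next lemma is a form of the Moore bound for irregular graphs, due to Alon, Hoory and Linial \cite{AHL}. We prove it using the entropy of the stationary non-backtracking walk, as in \cite{BR, Rah}.

\begin{lemma} \label{lem:moore}
Let $s > 0$. Suppose a Tanner graph has $m$ checks and at least $m+s$ bits of degree at most two. Then these bits contain a non-empty codeword of size $O\big((1 + m/s) \log (m+2)\big)$.
\end{lemma}

\begin{proof}
A bit of degree zero is a codeword, so assume there is none. Form a multigraph on the checks and one additional vertex. A bit of degree two is an edge between its checks, and a bit of degree one is an edge from its check to the additional vertex. Every cycle is a codeword, including loops and pairs of parallel edges. There are $v = m+1$ vertices and at least $v$ edges, so there is a cycle of length at most $m+1$. This suffices if $s \leq 2$.

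Suppose $s > 2$ and that the multigraph is simple. It has at least $v + \sigma$ edges, where $\sigma = \min\{s/2, v\}$. Repeatedly remove vertices of degree at most one. The number of edges minus the number of vertices never decreases, so we reach a non-empty graph with minimum degree at least two and average degree $\bar{d} \geq 2 + 2\sigma/v$.

Let $e_1, \ldots, e_j$ be the non-backtracking random walk on this graph, started from a uniform directed edge. Its transition matrix is doubly stochastic, so each $e_i$ is uniform. The chain rule for entropy, and the convexity of $x \log(x-1)$ on $[2,\infty)$, give
$$H[e_2, \ldots, e_j \mid e_1] = (j-1) \frac{\sum_a \deg a \, \log(\deg a - 1)}{\sum_a \deg a} \geq (j-1) \log(\bar{d} - 1) \geq (j-1) \frac{\sigma}{v}.$$
If there is no cycle of length at most $2j$, then the walk is determined by $e_1$ and its final vertex, and this entropy is at most $\log v$. Taking $j = \lfloor 2 + (v/\sigma) \log v \rfloor$, we find a cycle of length at most $4 + 2(v/\sigma) \log v$. Finally, $v/\sigma \leq 1 + 2m/s$.
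\end{proof}

\subsection{Even covers}

An \emph{even cover} in a hypergraph is a non-empty set of edges that covers each vertex an even number of times. Feige \cite{Fei} conjectured an analogue of the Moore bound for even covers, extending a result of Naor and Verstra\"ete \cite{NV}. It was proved up to logarithmic factors in \cite{GKM, HKM}, and in full by Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} and by Schmidhuber and Hastings \cite{SH}. We use the following version.
\smallskip

\paragraph{\textbf{Hypergraph Moore bound} \cite[Theorem 1.1]{SH}}
\emph{There are absolute constants $A$ and $B$ such that, for $r \geq 3$ and $1 \leq \ell \leq v$, every simple $r$-uniform hypergraph with $v$ vertices and more than $B v^{r/2} \ell^{1-r/2}$ edges has an even cover of size at most $A \ell \log (ev/\ell)$.}
\smallskip

We may assume that $A \geq 2$ and $B \geq 1$.

\begin{lemma} \label{lem:cover}
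Let $r \geq 3$, $M \geq 1$ and $1 \leq \ell \leq rM$ be integers. Suppose a Tanner graph has at most $M$ checks and more than $B (rM)^{r/2} \ell^{1-r/2}$ bits of degree $r$. Then these bits contain a non-empty codeword of size at most $A \ell \log (erM/\ell)$.
\end{lemma}

\begin{proof}
Label the checks by distinct elements of $\{1, \ldots, M\}$. For a bit of degree $r$, list its checks with multiplicity as $a_1, \ldots, a_r$, and associate to it the $r$-element set
$$\{(a_1,1), \ldots, (a_r,r)\} \subset \{1, \ldots, M\} \times \{1, \ldots, r\}.$$
Two bits with the same set form a codeword. If the sets are distinct, they form a simple hypergraph on $rM$ vertices, and each of its even covers is a codeword.
\end{proof}

\subsection{Operations on Tanner graphs}

Let $G$ have $n$ bits and $m$ checks, and let $n_i$ be the number of bits of degree $i$. Counting edges from both sides gives $Z(G) \geq m + \sum_{b} (\deg b - 3)$, where the sum is over all bits. If $n_0 = 0$, this reads
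\begin{equation} \label{eqn:count}
m + \sum_{b:\, \deg b \geq 4} (\deg b - 3) \leq Z(G) + 2n_1 + n_2.
\end{equation}
We use three operations.
\smallskip

\paragraph{\textbf{Deletion.}}
Remove a bit and its edges. The excess increases by at most 3. Every codeword of the new graph is a codeword of the old one.
\smallskip

\paragraph{\textbf{Contraction.}}
Remove a bit of degree two whose checks $a$ and $a'$ are distinct, and merge these checks. Multiple edges are kept, so all other bits retain their degrees. The excess does not increase, because one bit is lost and
$$1 + \max\{\deg a + \deg a' - 2, 3\} \leq \big(1 + \max\{\deg a, 3\}\big) + \big(1 + \max\{\deg a', 3\}\big) - 3.$$

\paragraph{\textbf{Peeling.}}
Remove a bit of degree one, its check, and all edges at that check. The excess decreases by at least 1, since the check contributed at least 4.

Call a Tanner graph \emph{clean} if it has no bit of degree zero and no two bits of degree one share a check. A graph that is not clean has a non-empty codeword of size at most two. In a clean graph, all bits of degree one can be peeled at once. A codeword $x$ of the resulting graph extends to a codeword of the original one: add each peeled bit whose check is joined to $x$ by an odd number of edges. If all bits had degree at most $\Delta$, the extension has size at most $(\Delta+1)|x|$.

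\section{Short codewords in Tanner graphs of small excess} \label{sec:short}

We wish to use \eqref{eqn:count} to show that few checks remain once most bits of degree two have been contracted. The obstacle is the term $2n_1$. The first proposition shows that if this term dominates, then at most two rounds of peeling expose a short cycle.

\begin{proposition} \label{prop:peel}
Let $G$ be a Tanner graph with $m$ checks, $u \geq 1$ bits of degree one and $q$ bits of degree two. Suppose that
$$\max\{Z(G), 0\} + q \leq u/100.$$
Then $G$ has a non-empty codeword of size $O(\log(m+2))$ whose bits all have degree at most $103$.
\end{proposition}

\begin{proof}
We may assume that $G$ is clean, so $m \geq u$. By \eqref{eqn:count},
$$m \leq 2.01\, u \quad \text{and} \quad \sum_{b:\, \deg b \geq 4} (\deg b - 3) \leq 1.01\, u.$$
Hence at most $u/100$ bits have degree greater than $103$. Delete them to obtain a clean graph $G_0$ with $Z(G_0) \leq 0.04\, u$. Peel its $u$ bits of degree one to obtain $G_1$. Writing $m_i$ for the number of checks of $G_i$, we have
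$$m_1 \leq 1.01\, u \quad \text{and} \quad Z(G_1) \leq -0.96\, u.$$

Undoing a round of peeling multiplies the size of a codeword by at most $104$. So it suffices to find a non-empty codeword of size $O(\log(m+2))$ in $G_1$, or in the graph $G_2$ obtained from $G_1$ by one more round. In particular, we may assume that these graphs are clean. Let $u_i$ and $q_i$ be the numbers of bits of degree one and two in $G_i$. Then \eqref{eqn:count} gives
\begin{equation} \label{eqn:surplus}
u_i + q_i \geq m_i - Z(G_i) - u_i \geq m_i + 0.96\, u - u_i \qquad (i = 1,2).
\end{equation}

If $u_1 \leq 0.9\, u$, then \eqref{eqn:surplus} allows us to apply Lemma \ref{lem:moore} to $G_1$ with $s = 0.06\, u$. Otherwise
$$u_2 \leq m_2 = m_1 - u_1 \leq 0.11\, u,$$
and we may apply Lemma \ref{lem:moore} to $G_2$ with $s = 0.85\, u$. In both cases the number of checks is at most $17s$, so the codeword obtained has size $O(\log(m+2))$.
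\end{proof}

The second proposition describes Tanner graphs that have no short codeword.

\begin{proposition} \label{prop:contract}
There is an absolute constant $C_0$ with the following property. Let $G, n, m, k$ and $Z$ be as in Theorem \ref{thm:excess}. Let $L \geq 1$ be an integer and put $T = \max\{Z,0\} + 2m/L$. If $d(G) > C_0 L \log n$, then:
\begin{enumerate}
\item $Z \geq -402\, m/L$.
\item There is a Tanner graph $G'$ with at most $201\,T$ checks and at least $k - 302\,T$ bits of degree three, such that $d(G) \leq 7L|x|$ for every non-empty codeword $x$ of $G'$ consisting of bits of degree three.
\end{enumerate}
\end{proposition}

\begin{proof}
For $C_0$ large the hypothesis gives $d(G) > L$. In particular, no bit has degree zero. Let $\Gamma$ be the multigraph on the checks whose edges are the bits of degree two. Call a component of $\Gamma$ \emph{small} if it has at most $L$ vertices, and \emph{large} otherwise. Cycles of $\Gamma$ are codewords, so every small component is a tree. Root each of these trees arbitrarily.

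In the union of the large components, choose a maximal set of vertices at pairwise distance greater than $2L$. Let $p$ be its size. The balls of radius $L$ around these vertices are disjoint and each has more than $L$ vertices, so $p \leq m/L$. By maximality, every vertex of a large component is within distance $2L$ of a chosen vertex. Breadth-first search from the chosen set therefore partitions the vertices of the large components into $p$ rooted trees of height at most $2L$.

Together with the small components, these trees form a rooted spanning forest of $\Gamma$. Contract all of its edges to obtain $G'$. If $G'$ has $m'$ checks then it has $k + m'$ bits, and $Z(G') \leq Z$.

Let $x$ be a non-empty codeword of $G'$. For each edge of $G$ from a bit of $x$ to a check $a$, add to $x$, modulo 2, the path in the forest from $a$ to its root. Every tree receives an even number of edges from $x$, so the result is a codeword of $G$. It contains $x$. Thus,
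\begin{equation} \label{eqn:lift}
d(G) \leq \sum_{b \in x} (1 + 2L \deg b).
\end{equation}
This is at most $7L|x|$ when all bits of $x$ have degree three.

Let $u$, $q$ and $h$ be the numbers of bits of $G'$ of degree one, two, and at least four. All edges of the small components have been contracted, so the bits of degree two in $G'$ meet only the $p$ checks that come from large components. Suppose $q > 2p$. Then $p \geq 1$, and Lemma \ref{lem:moore}, applied to these bits and checks with $s = p$, gives a non-empty codeword of size $O(\log n)$. By \eqref{eqn:lift} we get $d(G) = O(L \log n)$, which is impossible for $C_0$ large. Hence $q \leq 2m/L$, and
$$\max\{Z(G'), 0\} + q \leq T.$$
If $u \geq 100\,T$, then Proposition \ref{prop:peel} and \eqref{eqn:lift} lead to the same contradiction. So $u < 100\,T$.

Now \eqref{eqn:count}, applied to $G'$, gives
$$0 \leq m' + h \leq Z + 200\,T + 2m/L \leq 201\,T.$$
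If $Z < 0$ then $T = 2m/L$, and (1) follows. The same inequality bounds $m'$ and $h$. Finally, the number of bits of degree three in $G'$ is $k + m' - u - q - h \geq k - 302\,T$.
\end{proof}

\paragraph{\textbf{Proof of Theorem \ref{thm:excess}}}
For part I, take $L = \lfloor 402\, m/|Z| \rfloor + 1$. Conclusion (1) of Proposition \ref{prop:contract} fails, so $d(G) \leq C_0 L \log n$.

For part II, take $L = \lceil m/t \rceil$, so that $L \leq 1 + m/t$ and $T \leq 3t$. We may assume that $d(G) > C_0 L \log n$. The graph $G'$ of Proposition \ref{prop:contract} has at most $M = \lceil 603\, t \rceil$ checks. If $c$ is small, it has at least $k/2$ bits of degree three. Put
$$v = 3M \quad \text{and} \quad \ell = \lfloor 4B^2 v^3/k^2 \rfloor + 1.$$
Then $B v^{3/2} \ell^{-1/2} < k/2$. Also $v \leq 1812\, t \leq 1812\, ck$, so $\ell \leq v$ if $c$ is small. Moreover,
$$\frac{ev}{\ell} \leq \frac{e k^2}{4B^2 v^2} \leq \frac{k^2}{t^2}.$$
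Lemma \ref{lem:cover} provides a non-empty codeword $x$ of $G'$, consisting of bits of degree three, with
$$|x| \leq 2A \ell \log \frac{k}{t} = O\Big(\log n + \frac{t^3}{k^2} \log \frac{k}{t}\Big).$$
Since $d(G) \leq 7L|x|$, the theorem follows. \qed

\section{The critical window: proofs of Theorems \ref{thm:window}, \ref{thm:rate} and \ref{thm:ra}} \label{sec:window}

Constants in this section may depend on $w$, or on $r$ in the proof of Theorem \ref{thm:ra}. In the proof of Theorem \ref{thm:window} we take $\eps_0$ small and $n$ large, and we write
\begin{equation} \label{eqn:X}
m = n-k \quad \text{and} \quad X = (w-2)m - 3k = (w+1)\,\eps n.
\end{equation}
Note that $X$ is an integer, $k \geq n/5$ and $m \geq 2n/(w+1)$.

\subsection{Proof of the upper bounds in Theorem \ref{thm:window}}

Take a code that attains $d_w(n,k)$. Its dual has a basis consisting of at most $m$ vectors of weight at most $w$. Use these as checks, and add isolated checks until there are exactly $m$. By \eqref{eqn:excess}, the resulting Tanner graph has excess at most $X$.

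If $\eps < 0$, part I of Theorem \ref{thm:excess} gives $d_w(n,k) = O(|\eps|^{-1} \log n)$. This is the upper bound in part III.

For parts I and II, let $\rho = \max\{\eps, n^{-1/3}\}$ and apply part II of Theorem \ref{thm:excess} with $t = (w+1)\rho n$. We obtain
$$d_w(n,k) = O\Big( \rho^{-1} \big(\log n + \rho^3 n \log (1/\rho)\big)\Big).$$
The function $\rho^3 \log(1/\rho)$ is increasing on $(0, e^{-1/3})$, so $\rho^3 n \log(1/\rho) \geq \frac{1}{3} \log n$. Therefore $d_w(n,k) = O(\rho^2 n \log(1/\rho))$, which gives both upper bounds. \qed

\subsection{Proof of the lower bounds in Theorem \ref{thm:window}}

We prescribe the bits of degree two and choose the others at random. Let $\Gamma$ be a simple graph with maximum degree at most $w$. Give each vertex $a$ a set of $w - \deg_{\Gamma} a$ \emph{sockets}. Suppose the total number of sockets is $rN$, for integers $r \geq 3$ and $N \geq 1$.

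The \emph{random completion} of $\Gamma$ is the following Tanner graph. Its checks are the vertices of $\Gamma$. Each edge of $\Gamma$ is a bit of degree two. There are also $N$ \emph{new} bits of degree $r$, whose $rN$ edges are matched to the sockets by a uniformly random bijection. Every check then has degree $w$.

Given a real number $D > 0$, call a non-empty set of new bits \emph{bad} if it is the set of new bits of some codeword of size at most $D$. A bad set has at most $D$ elements. For $\theta > 0$, let
$$F(\theta) = \max_{a} \sum_{a'} e^{-\theta\, \dist_{\Gamma}(a,a')},$$
where $a'$ ranges over the component of $\Gamma$ that contains $a$.

\begin{lemma} \label{lem:moment}
For $1 \leq j \leq N$ and $\theta > 0$, the expected number of bad sets of size $j$ is at most
$$e^{\theta D} \left[ \frac{eN}{j} \Big( \frac{2ew\, j F(\theta)}{N} \Big)^{r/2} \right]^{j}.$$
\end{lemma}

\begin{proof}
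Fix a set $J$ of $j$ new bits. The set $\Sigma$ of sockets used by $J$ is uniform among all sets of $rj$ sockets. Suppose $J$ is bad. Then $J \cup Y$ is a codeword for some set $Y$ of at most $D$ edges of $\Gamma$. At each vertex, the edges of $Y$ and the sockets of $\Sigma$ are together even in number, so we may pair them off. Following these pairings splits $Y$ into closed trails and trails that join two sockets of $\Sigma$, where trails of length zero are allowed. So $rj = 2p$ is even, and $\Sigma$ can be split into $p$ pairs whose distances in $\Gamma$ sum to at most $D$.

The sum of $e^{-\theta\, \dist}$ over all ordered pairs of sockets in a common component is at most $rNwF(\theta)$. Hence at most $e^{\theta D} (rNwF(\theta))^p / p!$ sets of $2p$ sockets admit such a splitting. Using $p! \geq (p/e)^p$ and $\binom{rN}{2p} \geq (rN/2p)^{2p}$, we find that $J$ is bad with probability at most
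$$e^{\theta D} \Big( \frac{4ew\, p F(\theta)}{rN} \Big)^{p} = e^{\theta D} \Big( \frac{2ew\, j F(\theta)}{N} \Big)^{rj/2}.$$
There are at most $(eN/j)^j$ choices of $J$.
\end{proof}

\paragraph{\textbf{Below the window.}}
Suppose $n^{-1/3} \leq \eps \leq \eps_0$, so that $1 \leq X \leq m$. Let $\Gamma$ be a disjoint union of $X$ paths, as equal in size as possible, with $m$ vertices in total. Each path has at most $\lceil m/X \rceil \leq 1/\eps$ vertices. By \eqref{eqn:X}, the number of sockets is
$$(w-2)m + 2X = 3(k + X).$$
Take the random completion with $r = 3$ and $N = k + X$. It has $m$ checks and $(m - X) + N = n$ bits, so its code has dimension at least $k$.

For $1 \leq j \leq D$, choose $\theta = j/D$. Since $1 + 2/(e^{\theta} - 1) \leq 3/\theta$ for $\theta \leq 1$, we have
$$F(\theta) \leq \min\{1/\eps,\, 3D/j\}, \quad \text{and hence} \quad j F(\theta)^3 \leq 3D/\eps^2.$$
By Lemma \ref{lem:moment}, the expected number of bad sets of size $j$ is at most
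$$\Big( \frac{e^4 (2ew)^3\, j F(\theta)^3}{N} \Big)^{j/2} \leq \Big( \frac{C D}{\eps^2 n} \Big)^{j/2}.$$
If $D = c\, \eps^2 n$ with $c$ small, these numbers sum to less than 1. So some completion has no bad set. It also has no non-empty codeword without new bits, because $\Gamma$ is a forest. Its distance therefore exceeds $D$, which proves the lower bound in part I.
\smallskip

\paragraph{\textbf{Above the window.}}
Suppose $-\eps_0 \leq \eps \leq -(\log n/n)^{1/3}$. Put
$$s = \lceil \sqrt{n}\, \rceil \quad \text{and} \quad f = |X| + 3s.$$
Then $n^{2/3} \leq f \leq 2|X|$, and we may assume that $f \leq \min\{m/2,\, n/10\}$.

Erd\H{o}s and Sachs \cite{ES} proved that a cubic graph with $2f$ vertices and girth at least $g$ exists whenever $g \geq 3$ and $f \geq 2^{g-1}$; see also \cite[Section III.1]{Bol}. Take such a graph with girth at least $\log_2 f$. Subdivide its $3f$ edges as evenly as possible to obtain a graph $\Gamma$ with $m$ vertices and $m+f$ edges. Each original edge becomes a path of length at least
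$$L = \Big\lfloor \frac{m+f}{3f} \Big\rfloor \geq \frac{c_1}{|\eps|},$$
where $c_1 > 0$ depends only on $w$. The girth of $\Gamma$ is at least $L \log_2 f \geq \frac{2}{3} L \log n$.

By \eqref{eqn:X}, the number of sockets is $(w-2)m - 2f = 3N$, where $N = k - f + s \geq n/10$. The random completion with $r=3$ has $m$ checks and $(m+f) + N = n+s$ bits.

A path of length $i$ in $\Gamma$ has at most $1 + i/L$ interior vertices of degree three. So at most $6 \cdot 2^{i/L}$ such paths start at any vertex. For $1 \leq j \leq D$, choose $\theta = j/D + 1/L$. Then
$$F(\theta) \leq 6 \sum_{i \geq 0} e^{-ij/D} \leq 12 D/j.$$
Put $y = e^2 N (24ewD/N)^{3/2}$. By Lemma \ref{lem:moment}, the expected number of bad sets is at most
\begin{equation} \label{eqn:bad}
e^{D/L} \sum_{j \geq 1} (y/j)^j \leq \exp\{D/L + y\}.
\end{equation}

Let $D = c\, |\eps|^{-1} \log n$. Then $D/L \leq (c/c_1) \log n$. Since $|\eps|^3 n \geq \log n$, we also have
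$$y = O\big(D^{3/2} n^{-1/2}\big) = O\big(c^{3/2} \log n\big).$$
Thus, for $c$ small, $D$ is less than the girth of $\Gamma$ and \eqref{eqn:bad} is at most $\sqrt{n}$. Fix a completion with at most $s$ bad sets. Delete exactly $s$ new bits, including one from each bad set. The remaining graph has $n$ bits, $m$ checks of degree at most $w$, and distance greater than $D$. This proves the lower bound in part III.
\smallskip

\paragraph{\textbf{Inside the window.}}
Let $k' = \lceil \Rc\, n + n^{2/3} (\log n)^{1/3} \rceil$. In the range of part II we have $k \leq k'$, and part III applies to $k'$. Hence
$$d_w(n,k) \geq d_w(n,k') \geq c\, n^{1/3} (\log n)^{2/3}.$$
This completes the proof of Theorem \ref{thm:window}. \qed

\subsection{Proof of Theorem \ref{thm:rate}}

Let $c$ and $C$ be the constants of Theorem \ref{thm:window}, and let $\delta$ be small. For $k = \lfloor (\Rc - \sqrt{\delta/c}\,)\, n \rfloor$ and $n$ large, part I of that theorem gives $d_w(n,k) \geq \delta n$. So $R_w(\delta) \geq \Rc - \sqrt{\delta/c}$.

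For the upper bound, put
$$\eta = \sqrt{\frac{\delta}{2C \log(1/\delta)}} \quad \text{and} \quad k = \lceil (\Rc - \eta)\, n \rceil.$$
For $\delta$ small we have $\delta \leq \eta \leq \eps_0$, and $x^2 \log(1/x)$ is increasing on $(0,\eta]$. For $n$ large, part I then gives
$$d_w(n,k) \leq C \eta^2 n \log(1/\eta) \leq \delta n/2.$$
The same bound holds for every larger $k$. Hence $R_w(\delta) \leq \Rc - \eta$. \qed

\subsection{Proof of Theorem \ref{thm:ra}}

Since $Q$ has no zero row, $rk \geq m$, and so $k \geq n/(r+1)$. By adjusting the constants we may assume that $n$ is large. Choose $c_2 > 0$ with $B (r c_2)^{r/2} < 1$, and put $M = \min\{m, \lfloor c_2 k^{2/r} \rfloor\}$.

Partition the vertices of the cycle into $M$ arcs, each with at most $\lceil m/M \rceil = O(n^{1-2/r})$ vertices, and contract every arc. The resulting Tanner graph has $M$ checks and $k > B(rM)^{r/2}$ bits of degree $r$. By Lemma \ref{lem:cover} with $\ell = 1$, these bits contain a non-empty codeword $x$ of size $O(\log n)$. As in \eqref{eqn:lift}, it extends to a codeword of the original code of size at most
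$$\big(1 + r \lceil m/M \rceil\big) |x| = O\big(n^{1-2/r} \log n\big).$$

For the lower bound, let $\Gamma$ be the cycle of length $m = rk$, and take its random completion with $w = 3$ and $N = k$. Each vertex has exactly one socket, so the new bits form a matrix $Q$ of the required kind. For $1 \leq j \leq D$ and $\theta = j/D$ we have $F(\theta) \leq 3D/j$. By Lemma \ref{lem:moment}, the expected number of bad sets is at most
$$\sum_{j \geq 1} (y/j)^j \leq e^y - 1, \quad \text{where} \quad y = e^2 k\, (18eD/k)^{r/2}.$$
This is less than 1 if $D = c\, n^{1-2/r}$ with $c$ small. The only non-empty codeword without new bits is the whole cycle, which has size $m > D$. So some completion has distance greater than $D$. \qed

\section{Future directions} \label{sec:future}

The logarithmic gaps in Theorem \ref{thm:window} enter only through the hypergraph Moore bound. Does every 3-uniform hypergraph with $v$ vertices and more than $B v^{3/2} \ell^{-1/2}$ edges, for a suitable constant $B$, have an even cover of size $O(\ell + \log v)$? If so, the argument of Section \ref{sec:window} with $\rho = \max\{\eps, (\log n/n)^{1/3}\}$ would show that $d_w(n,k)$ has exact order $\eps^2 n + n^{1/3} (\log n)^{2/3}$ throughout parts I and II. In particular, $\Rc - R_w(\delta)$ would have exact order $\sqrt{\delta}$.

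\begin{thebibliography}{99}

\bibitem{AHL} N.~Alon, S.~Hoory and N.~Linial, \emph{The Moore bound for irregular graphs}, Graphs Combin. \textbf{18} (2002), 53--57.

\bibitem{AG} O.~Alrabiah and V.~Guruswami, \emph{Binary code rate bounds via classical--quantum channels}, arXiv:2608.09347.

\bibitem{AT} I.~Andriyanova and J.-P.~Tillich, \emph{Designing a good low-rate sparse-graph code}, arXiv:1010.1911.

\bibitem{AGRSZ} F.~Arnault, P.~Gaborit, W.~Rozendaal, N.~Saussay and G.~Z\'emor, \emph{Upper bounds on the minimum distance of structured LDPC codes}, preprint, 2025.

\bibitem{BR} S.~A.~Babu and J.~Radhakrishnan, \emph{An entropy-based proof for the Moore bound for irregular graphs}, in Perspectives in Computational Complexity, Birkh\"auser, 2014.

\bibitem{BKNPW} A.~S.~Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti and R.~Wang, \emph{The hypergraph Moore bound}, arXiv:2607.14068.

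\bibitem{BMS} L.~Bazzi, M.~Mahdian and D.~A.~Spielman, \emph{The minimum distance of turbo-like codes}, IEEE Trans. Inform. Theory \textbf{55} (2009), 6--15.

\bibitem{BL} Y.~Ben-Haim and S.~Litsyn, \emph{Upper bounds on the rate of LDPC codes as a function of minimum distance}, IEEE Trans. Inform. Theory \textbf{52} (2006), 2092--2100.

\bibitem{Bol} B.~Bollob\'as, \emph{Extremal Graph Theory}, Academic Press, 1978.

\bibitem{Bre} M.~Breiling, \emph{A logarithmic upper bound on the minimum distance of turbo codes}, IEEE Trans. Inform. Theory \textbf{50} (2004), 1692--1710.

\bibitem{BKLM} D.~Burshtein, M.~Krivelevich, S.~Litsyn and G.~Miller, \emph{Upper bounds on the rate of LDPC codes}, IEEE Trans. Inform. Theory \textbf{48} (2002), 2437--2449.

\bibitem{ES} P.~Erd\H{o}s and H.~Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

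\bibitem{Fei} U.~Feige, \emph{Small linear dependencies for binary vectors of low weight}, in Building Bridges, Springer, 2008, 283--307.

\bibitem{Gal} R.~G.~Gallager, \emph{Low-Density Parity-Check Codes}, MIT Press, 1963.

\bibitem{GKM} V.~Guruswami, P.~K.~Kothari and P.~Manohar, \emph{Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random}, Proc. STOC, 2022.

\bibitem{HKM} J.-T.~Hsieh, P.~K.~Kothari and S.~Mohanty, \emph{A simple and sharper proof of the hypergraph Moore bound}, Proc. SODA, 2023.

\bibitem{IS} E.~Iceland and A.~Samorodnitsky, \emph{On coset leader graphs of LDPC codes}, IEEE Trans. Inform. Theory \textbf{61} (2015); arXiv:1402.5051.

\bibitem{KU} N.~Kahale and R.~Urbanke, \emph{On the minimum distance of parallel and serially concatenated codes}, Proc. IEEE ISIT, 1998.

\bibitem{NV} A.~Naor and J.~Verstra\"ete, \emph{Parity check matrices and product representations of squares}, Combinatorica \textbf{28} (2008), 163--185.

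\bibitem{OTA} A.~Otmani, J.-P.~Tillich and I.~Andriyanova, \emph{On the minimum distance of generalized LDPC codes}, Proc. IEEE ISIT, 2007.

\bibitem{Rah} M.~Rahman, \emph{A lower bound on the spectrum of unimodular networks}, arXiv:1609.02209.

\bibitem{SH} A.~Schmidhuber and M.~B.~Hastings, \emph{A spectral proof of the hypergraph Moore bound}, arXiv:2607.26028.

\bibitem{SY} C.~Shangguan and Y.~Yang, \emph{Improved rate-versus-distance upper bounds for LDPC codes}, arXiv:2605.01213.

\bibitem{TZ} J.-P.~Tillich and G.~Z\'emor, \emph{On the minimum distance of structured LDPC codes with two variable nodes of degree 2 per parity-check equation}, Proc. IEEE ISIT, 2006.

\end{thebibliography}

\end{document}
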